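\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title[Orderability and contact homeomorphisms]{Topological invariance of orderability\\ for closed contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A homeomorphism between contact manifolds is called contact if it is locally a uniform limit of contact embeddings. We prove that contact homeomorphisms between closed manifolds preserve orderability in the sense of Eliashberg and Polterovich. This holds in every dimension, with no assumption on fillings or on the conformal factors of the approximations. It follows that $S^{2n-1}$, $n\geq 4$, carries a Stein fillable contact structure which is not even homeomorphic to the standard one.

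More generally, we show that a contact homeomorphism identifies the universal covers of the two contactomorphism groups, together with their products, orders and fragmentation metrics, up to a bounded error. In particular it identifies their spaces of homogeneous quasimorphisms.
\end{abstract}

\maketitle

\section{{\bf Introduction}}

A closed contact manifold is orderable if it has no contractible positive loop of contactomorphisms. This notion, due to Eliashberg and Polterovich \cite{EP}, is one of the basic dividing lines of contact topology. It is closely tied to contact non-squeezing \cite{EKP}, and it separates manifolds which are all tight and fillable. For instance, the standard sphere $S^{2n-1}$, $n\ge2$, is not orderable \cite{EKP}, and neither is the boundary of a subcritical Weinstein domain of dimension at least six \cite{HS}. On the other hand, the boundary of a Liouville domain with non-zero symplectic cohomology is orderable \cite{CCD}; see also \cite{AM, CHK}.

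A diffeomorphism which is a uniform limit of contactomorphisms is a contactomorphism \cite{MS}. One is thus led to ask which parts of contact topology are preserved by contact homeomorphisms. There is now a good deal of information about submanifolds \cite{Us, St, DS} and about the group of contact homeomorphisms of a fixed manifold \cite{SeS}. These works concern global limits of contactomorphisms. To compare two different contact manifolds one needs the local notion, whose symplectic version appears in \cite{BO}. We know of no earlier result in dimension greater than three which distinguishes two fillable contact structures on the same manifold up to homeomorphisms of this kind.

In this paper we show that orderability is preserved, and with it the large scale geometry of the contactomorphism group. Section \ref{sec:prelim} fixes the notation, and section \ref{sec:main} states the results. In section \ref{sec:order} we explain how to carry isotopies across a contact homeomorphism, and we prove the invariance of orderability. The bound on $C^0$-small isotopies used there is established in section \ref{sec:small}. Section \ref{sec:coarse} treats the fragmentation metric and quasimorphisms.

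\subsection{Preliminaries on contact isotopies}\label{sec:prelim}

Throughout, $(Y,\xi)$ is a closed, connected, cooriented contact manifold of dimension at least three. We fix a contact form $\alpha$ and a Riemannian distance $d$. The Reeb vector field is $R$ and its flow is $R_t$. For a second manifold $Y'$ the same objects carry a prime.

An \emph{isotopy} is a smooth path $(f_t)_{t\in[0,1]}$ of contactomorphisms with $f_0=\id$. Its Hamiltonian is $H^f_t=\alpha(\dot f_t\circ f_t^{-1})$, and its conformal factor $\kappa^f_t$ is defined by $f_t^*\alpha=e^{\kappa^f_t}\alpha$. Every smooth function on $[0,1]\times Y$ is the Hamiltonian of a unique isotopy. For pointwise products one has
\begin{equation}\label{eq:ham}
H^{fg}_t=H^f_t+(e^{\kappa^f_t}H^g_t)\circ f_t^{-1},\qquad
H^{f^{-1}g}_t=e^{-\kappa^f_t}\,\big((H^g_t-H^f_t)\circ f_t\big).
\end{equation}
If $\psi$ is a contact embedding with $\psi^*\alpha'=e^{\kappa}\alpha$, then $\psi f_t\psi^{-1}$ has Hamiltonian $(e^\kappa H^f_t)\circ\psi^{-1}$.

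Let $G(Y)$ be the group of isotopies modulo homotopy with fixed endpoints. This is the universal cover of the identity component of the contactomorphism group. We also write $R_S$ for the class of $t\mapsto R_{St}$. For an open set $V\subset Y$, let $G(V)\subset G(Y)$ be the subgroup of classes of isotopies supported in a compact subset of $V$.

Write $f\geq 1$ if $f$ is represented by an isotopy with non-negative Hamiltonian, and $f\leq g$ if $gf^{-1}\geq1$. This relation is reflexive, transitive, and invariant under left and right multiplication. The manifold $Y$ is \emph{orderable} if it is also antisymmetric. By \cite[Criterion 1.2.C]{EP}, $Y$ is not orderable exactly when some contractible loop has a strictly positive Hamiltonian.

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item If $|H^f_t|\leq m(t)$ for a smooth function $m$ with $\int m\leq S$, then $R_{-S}\leq f\leq R_S$.
\item The following are equivalent: $Y$ is not orderable; $f\leq1$ for all $f\in G(Y)$; $R_1\leq 1$.
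\end{enumerate}
\end{lem}

\begin{proof}
Put $M(t)=\int_0^tm$. By (\ref{eq:ham}), the isotopies $R_{M(t)}f_t$ and $f_t^{-1}R_{M(t)}$ are non-negative. This gives (1).

If a contractible loop $\ell_t$ has Hamiltonian at least $c>0$, then $R_{-ct}\ell_t$ is non-negative, so $R_c\leq1$. By (1), any $f$ satisfies $f\leq R_{jc}\leq 1$ for some positive integer $j$. Finally, if $R_1\leq1$ then $1\leq R_s\leq1$ for $0<s<1$, while $R_s\neq1$ for small $s$.
\end{proof}

A \emph{Darboux ball} is the image of a closed round ball centered at the origin of the standard $\RR^{2n+1}$ under a contact embedding. Contact dilations show that it can be moved by an isotopy into any non-empty open set. The \emph{fragmentation norm} $\nu(f)$ is the least number of factors needed to write $f\in G(Y)$ as a product of elements, each supported in a Darboux ball; see \cite{CS, FPR}. It is conjugation invariant, so $\rho(f,g)=\nu(fg^{-1})$ is a bi-invariant metric.

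A \emph{quasimorphism} is a function $q:G(Y)\to\RR$ for which $q(fg)-q(f)-q(g)$ is bounded. It is \emph{homogeneous} if $q(f^m)=mq(f)$ for all integers $m$, and \emph{monotone} if $f\leq g$ implies $q(f)\leq q(g)$. Homogeneous quasimorphisms are conjugation invariant, and every quasimorphism is at bounded distance from a unique homogeneous one. We denote the space of homogeneous quasimorphisms by $Q(Y)$. Monotone examples were constructed by Givental \cite{Gv} and by Borman and Zapolsky \cite{BZ}.

\subsection{Main Results}\label{sec:main}

\begin{defn}\label{def:homeo}
A homeomorphism $h:Y\to Y'$ is a \emph{contact homeomorphism} if every point of $Y$ has an open neighborhood $U$ on which $h$ is the uniform limit of coorientation preserving contact embeddings $h_k:U\to Y'$.
\end{defn}

No compatibility is required between the approximations on different open sets, and nothing is assumed about their derivatives. The inverse of a contact homeomorphism is again one; see Lemma \ref{lem:local}.

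\subsubsection{{\bf Invariance of orderability}}

\begin{thm}\label{thm:order}
Let $h:Y\to Y'$ be a contact homeomorphism. Then $Y$ is orderable if and only if $Y'$ is orderable.
\end{thm}

The obvious attempt is to cut a positive loop into pieces of small support and to conjugate each piece by a local approximation of $h$. This meets two difficulties. The resulting path does not close up. Moreover, its Hamiltonian has no positive lower bound which is uniform in the approximation, since the conformal factors are not controlled.

We deal with the first difficulty by transporting homotopies as well as isotopies. The error is then a whole $C^0$-small isotopy, rather than a single $C^0$-small map. We avoid the second by starting from a long Reeb flow on $Y'$, moving it to $Y$, and moving it back. The errors are absorbed by the following bound.

\begin{prop}\label{prop:small}
There are constants $\delta,S>0$, depending on $Y$, with the following properties. Let $\cB\subset G(Y)$ be the set of classes of isotopies which satisfy $d(f_t(x),x)\leq\delta$ for all $t$ and $x$.
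\begin{enumerate}
\item Every $f\in\cB$ satisfies $R_{-S}\leq f\leq R_S$.
\item Every conjugation invariant norm and every homogeneous quasimorphism on $G(Y)$ is bounded on $\cB$. It is also bounded on the set of elements supported in Darboux balls.
\end{enumerate}
\end{prop}

The method behind this proposition is not new. Courte and Massot \cite{CM} use a contracting flow associated with an open book to bound conjugation invariant norms. Hedicke and Shelukhin \cite{HS} use such a flow to bound the contact Hofer norm on the complement of the skeleton of a page, and part (1) can be deduced from their results. We give a direct proof in section \ref{sec:small}.

Theorem \ref{thm:order} produces contact structures which are exotic in the topological sense.

\begin{cor}\label{cor:exotic}
For $n\geq4$, the sphere $S^{2n-1}$ has a Stein fillable contact structure which is not contact homeomorphic to the standard one. More generally, suppose $(Y,\xi)$ is non-orderable, Liouville fillable, and of dimension at least seven. Then $Y$ has a Liouville fillable contact structure which is not contact homeomorphic to $\xi$.
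\end{cor}

\subsubsection{{\bf The coarse geometry of the contactomorphism group}}

Conjugation by $h$ does not preserve smoothness, so it gives no map from $G(Y)$ to $G(Y')$. It does give one up to bounded error.

\begin{thm}\label{thm:coarse}
Let $h:Y\to Y'$ be a contact homeomorphism. There are maps $h_*:G(Y)\to G(Y')$ and $h^*:G(Y')\to G(Y)$, and a constant $C$, such that for all $f,g\in G(Y)$:
\begin{enumerate}
\item $\rho'(h_*(fg),\,h_*f\cdot h_*g)\leq C$;
\item $\rho(h^*h_*f,\,f)\leq C$;
\item $|\rho'(h_*f,h_*g)-\rho(f,g)|\leq C$;
\item if $f\leq g$, then $h_*f\leq R'_C\cdot h_*g$.
\end{enumerate}
The same holds with the roles of $Y$ and $Y'$ exchanged.
\end{thm}

The error in (3) is purely additive. In particular, boundedness of the fragmentation norm is a topological invariant.

\subsubsection{{\bf Application to quasimorphisms}}

After homogenization the errors disappear.

\begin{thm}\label{thm:qm}
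A contact homeomorphism $h:Y\to Y'$ induces a linear isomorphism $Q(Y')\to Q(Y)$, under which monotone quasimorphisms correspond to monotone quasimorphisms.
\end{thm}

\begin{rem}
Our argument uses the contractibility of the positive loop in an essential way. We do not know whether the existence of a positive loop which is not required to be contractible is a topological invariant. Nor do we prove an analogue of Theorem \ref{thm:coarse}(3) for the contact Hofer metric.
\end{rem}

\section{{\bf Proof of the invariance of orderability}}\label{sec:order}

Fix a contact homeomorphism $h:Y\to Y'$. Let $\delta,S,\cB$ and $\delta',S',\cB'$ be given by Proposition \ref{prop:small} for $Y$ and $Y'$.

\begin{defn}
Let $f\in G(Y)$. An element $f'\in G(Y')$ is a \emph{copy} of $f$ if the two classes have representatives with
$$d'\big(f'_t(y),\,hf_th^{-1}(y)\big)\leq\delta'/2\qquad\text{for all $t$ and $y$.}$$
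A sequence $f'_k\in G(Y')$ \emph{approximates} $f$ if its terms have representatives which converge to $hf_th^{-1}$ uniformly in $(t,y)$, for some fixed representative $f_t$ of $f$. Copies and approximating sequences of elements of $G(Y')$ are defined in the same way, using $h^{-1}$ and $\delta$.
\end{defn}

We record two consequences of uniform continuity.
\begin{itemize}
\item[(A)] If $f'_k$ approximates $f$ and $g'_k$ approximates $g$, then $f'_kg'_k$ approximates $fg$ and $(f'_k)^{-1}$ approximates $f^{-1}$.
\item[(B)] If $f'_k$ approximates $f$, then for large $k$ the element $f'_k$ is a copy of $f$, and $f$ is a copy of $f'_k$.
\end{itemize}
The second half of (B) holds because $h^{-1}f'_{k,t}h$ converges uniformly to $f_t$.

\begin{prop}\label{prop:copy}
\begin{enumerate}
\item Every $f\in G(Y)$ has an approximating sequence. If $f\geq1$, all of its terms can be chosen $\geq1$.
\item If $f'$ and $f''$ are copies of the same element, then $f'(f'')^{-1}$ is a product of three elements of $\cB'$.
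\end{enumerate}
The same statements hold for $h^{-1}$.
\end{prop}

We first deduce the main theorem.

\begin{proof}[Proof of Theorem \ref{thm:order}]
By symmetry it suffices to assume that $Y$ is not orderable and to show that $Y'$ is not orderable. Put $T=3S'+1$, and choose a sequence in $G(Y)$ which approximates $R'_T\in G(Y')$. Let $g$ be a late term of this sequence. By (B), $R'_T$ is a copy of $g$.

Since $Y$ is not orderable, Lemma \ref{lem:basic} gives $g^{-1}\geq1$. By Proposition \ref{prop:copy}(1), together with (A) and (B), $g$ has a copy $g'$ with $g'\leq1$.

Now $R'_T$ and $g'$ are copies of the same element. Propositions \ref{prop:copy}(2) and \ref{prop:small}(1) give
$$R'_T\leq R'_{3S'}\cdot g'\leq R'_{3S'}.$$
Hence $R'_1\leq1$, and $Y'$ is not orderable by Lemma \ref{lem:basic}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:exotic}]
For $n\geq4$ there is a contractible Stein domain $W_0$ of real dimension $2n$ with non-zero symplectic cohomology \cite{SS, Mc}. Its boundary is simply connected, so $W_0$ is diffeomorphic to a ball by the $h$-cobordism theorem. The contact manifold $\partial W_0$ is orderable \cite{CCD}, and the standard sphere is not \cite{EKP}. Theorem \ref{thm:order} gives the first statement.

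For the second, let $W$ be a Liouville filling of $(Y,\xi)$. The boundary connected sum $W\natural W_0$ is a Liouville domain diffeomorphic to $W$, and it contains $W_0$ as a Liouville subdomain. Viterbo's transfer map \cite{Vi} is a unital ring homomorphism, so the symplectic cohomology of $W\natural W_0$ is non-zero. Its boundary is therefore orderable, and Theorem \ref{thm:order} applies again.
\end{proof}

The proof of Proposition \ref{prop:copy} uses two lemmas. By a \emph{family} we mean a smooth map $(s,t)\mapsto F(s,t)$ from $[0,1]^2$ to the contactomorphism group, with $F(s,0)=\id$ for all $s$. An isotopy is a family which does not depend on $s$.

\begin{lem}\label{lem:local}
Suppose $h|_U$ is the uniform limit of coorientation preserving contact embeddings $h_k$. Let $F$ be a family supported in a compact set $K\subset U$. Define $F_k=h_kFh_k^{-1}$ on $h_k(U)$, and $F_k=\id$ elsewhere. Then $F_k$ is a family on $Y'$, and $F_k\to hFh^{-1}$ uniformly. If $F$ is a non-negative isotopy, so is $F_k$. Furthermore, $h^{-1}$ is a contact homeomorphism.
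\end{lem}

\begin{proof}
The map $F_k$ is smooth because $h_k(K)$ is a compact subset of the open set $h_k(U)$. The statement about signs follows from the formula for the Hamiltonian of a conjugate.

Let $K_1\subset U$ be a compact neighborhood of $K$. We claim that
\begin{equation}\label{eq:cover}
h(K)\subset h_k(K_1)\qquad\text{for large $k$.}
\end{equation}
Cover $K$ by finitely many closed coordinate balls $D$ such that the concentric ball $3D$ lies in $K_1$. The maps $h^{-1}h_k$ converge uniformly to the inclusion. So for large $k$ and every $x\in D$, the map $z\mapsto x+z-h^{-1}h_k(z)$ sends $2D$ into itself. By Brouwer's theorem it has a fixed point $z$, and then $h_k(z)=h(x)$. This proves (\ref{eq:cover}).

If $y\notin h_k(K_1)$, then both $F_k$ and $hFh^{-1}$ fix $y$. Suppose $y=h_k(x)$ with $x\in K_1$, and let $\epsilon_k=\sup_U d'(h_k,h)$. Then $y$ is within $\epsilon_k$ of $h(x)$, and $F_k(y)=h_k(Fx)$ is within $\epsilon_k$ of $hFh^{-1}(h(x))$. Since the homeomorphisms $hF(s,t)h^{-1}$ are equicontinuous, the uniform convergence follows.

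Finally, by (\ref{eq:cover}), the contact embeddings $h_k^{-1}$ are defined on the interior of $h(K)$ for large $k$. They converge uniformly to $h^{-1}$ there, because $h^{-1}h_k$ converges uniformly to the inclusion. As $K\subset U$ is arbitrary, $h^{-1}$ is a contact homeomorphism.
\end{proof}

The second lemma is the usual fragmentation lemma, with parameters and signs.

\begin{lem}\label{lem:frag}
Let $U_1,\dots,U_m$ be an open cover of $Y$.
\begin{enumerate}
\item Every family is a finite pointwise product of families, each supported in a compact subset of some $U_j$.
\item Every $f\geq1$ is represented by a finite pointwise product of non-negative isotopies, each supported in a compact subset of some $U_j$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a partition of unity $\chi_j$, and compact neighborhoods $K_j\subset U_j$ of the supports of the $\chi_j$.

First consider an isotopy $(\Phi_w)_{w\in[0,1]}$ whose Hamiltonian $L$ is $C^1$-small. Let $\Phi^j$ be generated by $(\chi_1+\dots+\chi_j)L$, with $\Phi^0=\id$, and put $\Psi^j=(\Phi^{j-1})^{-1}\Phi^j$. Then $\Phi=\Psi^1\cdots\Psi^m$. By (\ref{eq:ham}), the Hamiltonian of $\Psi^j$ is a positive function times $(\chi_jL_w)\circ\Phi^{j-1}_w$. Since $\Phi^{j-1}$ is uniformly close to the identity, $\Psi^j$ is supported in $K_j$. The factors depend smoothly on $L$. They are non-negative if $L\geq0$, and trivial if $L=0$.

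Now let $F$ be a family. For $1\leq i\leq N$, consider the isotopy
$$w\mapsto F\Big(s,\tfrac{(i-1+w)t}{N}\Big)\,F\Big(s,\tfrac{(i-1)t}{N}\Big)^{-1}.$$
Its Hamiltonian depends smoothly on $(s,t)$ and vanishes when $t=0$. It is uniformly $C^1$-small when $N$ is large. The product of the endpoints of these isotopies, taken from $i=N$ down to $i=1$, is $F(s,t)$. Splitting each isotopy as above and setting $w=1$ proves (1).

For (2), take $F$ to be a non-negative representative of $f$ and set $t=1$. The $N$ isotopies above are non-negative, and their pointwise product represents $f$. Split each of them as before.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:copy}]
Cover $Y$ by finitely many open sets as in Definition \ref{def:homeo}. Given a family $F$ on $Y$, fragment it by Lemma \ref{lem:frag}(1), and apply Lemma \ref{lem:local} to each factor. Multiplying the results, we obtain families on $Y'$ which converge uniformly to $hFh^{-1}$. Applied to an isotopy, this gives an approximating sequence. If $f\geq1$, we use the factors from Lemma \ref{lem:frag}(2) instead, and all the resulting isotopies are non-negative. This proves (1).

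For (2), choose representatives $f'_t$ and $f''_t$ within $\delta'/2$ of $hf^0_th^{-1}$ and $hf^1_th^{-1}$ respectively, where $f^0_t$ and $f^1_t$ represent the same class. Let $F$ be a family with $F(0,t)=f^0_t$ and $F(1,t)=f^1_t$, such that $F(s,1)$ does not depend on $s$. By the previous paragraph there is a family $F'$ on $Y'$ within $\delta'/2$ of $hFh^{-1}$. Consider the three isotopies
$$t\mapsto f'_t\,F'(0,t)^{-1},\qquad t\mapsto F'(1-t,1)\,F'(1,1)^{-1},\qquad t\mapsto F'(1,t)\,(f''_t)^{-1}.$$
At each time, each of them has the form $AB^{-1}$, where $A$ and $B$ are within $\delta'/2$ of one and the same homeomorphism. Hence it moves every point by at most $\delta'$, and the three classes $\beta_1,\beta_2,\beta_3$ lie in $\cB'$. The square $F'$ shows that $[F'(0,\cdot)]=\beta_2\,[F'(1,\cdot)]$. Therefore $f'=\beta_1\beta_2\beta_3f''$.
\end{proof}

\section{{\bf Bounds for $C^0$-small isotopies}}\label{sec:small}

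In this section we prove Proposition \ref{prop:small}. We cover $Y$ by two open sets, each of which is contracted by a contact flow, and we split a small isotopy into two factors supported in these sets.

\subsection{{\bf A contracting flow}}

The contact vector field $X$ of a function $u$ is determined by $\alpha(X)=u$ and $\iota_Xd\alpha=du(R)\,\alpha-du$. It satisfies
\begin{equation}\label{eq:X}
\mathcal L_X\alpha=du(R)\,\alpha,\qquad du(X)=du(R)\,u.
\end{equation}

\begin{lem}\label{lem:uv}
There are smooth functions $u,v:Y\to\RR$ and a constant $\theta>0$ such that the contact vector field $X$ of $u$ has the following properties:
\begin{itemize}
\item[(a)] $dv(X)>0$ on $\{|v|\leq2\theta\}$;
\item[(b)] $du(R)\leq-\theta/2$ on $\{v\geq\theta\}$, and $du(R)\geq\theta/2$ on $\{v\leq-\theta\}$.
\end{itemize}
\end{lem}

\begin{proof}
Let $J$ be a complex structure on $\xi$ compatible with $d\alpha$. Use the metric which equals $d\alpha(\cdot,J\cdot)$ on $\xi$ and makes $R$ a unit normal to $\xi$. We need the theorem of Ibort, Mart\'\i nez-Torres and Presas \cite{IMP}, in the form stated by Giroux \cite[proof of Th\'eor\`eme 10]{Gi}. It provides constants $C,\eta>0$ and functions $s_k:Y\to\CC$, for all large $k$, such that
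$$|s_k|\leq C,\qquad |ds_k-iks_k\alpha|\leq Ck^{1/2},\qquad|\bar\partial_\xi s_k|\leq C$$
everywhere, and $|\partial_\xi s_k|\geq\eta k^{1/2}$ wherever $|s_k|\leq\eta$. Here $\partial_\xi s_k$ and $\bar\partial_\xi s_k$ are the $J$-linear and $J$-antilinear parts of $ds_k|_\xi$.

Write $s_k=a+iv$, and put $u=a/k$ and $\theta=\eta/4$. Evaluating the second estimate on $R$ gives
$$du(R)=-v+O(k^{-1/2}),\qquad dv(R)=ka+O(k^{1/2}).$$
The first of these implies (b) for large $k$.

Let $\nabla$ denote the gradient along $\xi$. Then $X=uR+J\nabla u$, and $|\nabla a|=O(k^{1/2})$. The bound on $\bar\partial_\xi s_k$ gives $dv(Jw)=da(w)+O(|w|)$ for $w\in\xi$. Consequently
$$dv(X)=a^2+\frac{|\nabla a|^2}{k}+O(k^{-1/2}).$$
Suppose $|v|\leq\eta/2$. If $|a|\geq\eta/2$, the first term is at least $\eta^2/4$. Otherwise $|s_k|\leq\eta$, and the second term is bounded below by a positive constant independent of $k$. So (a) holds for large $k$.
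\end{proof}

Fix such $u,v,\theta$, and put
$$V_+=\{v>-\theta\},\qquad V_-=\{v<\theta\}.$$
Replacing $(u,v)$ by $(-u,-v)$ preserves (a) and (b) and exchanges $V_+$ with $V_-$. It is therefore enough to study $V_+$.

Let $\phi^t$ be the flow of $X$, and write $(\phi^t)^*\alpha=e^{\kappa_t}\alpha$. By (\ref{eq:X}),
$$\kappa_t=\int_0^tdu(R)\circ\phi^r\,dr,\qquad u\circ\phi^t=e^{\kappa_t}u.$$
By (a), the sets $\{v\geq\theta\}$ and $\{v\geq2\theta\}$ are forward invariant, and all of $V_+$ enters the latter in bounded time. By (b), there is then a constant $A>0$ such that
\begin{equation}\label{eq:decay}
e^{\kappa_t}\leq Ae^{-\theta t/2}\quad\text{and}\quad|u\circ\phi^t|\leq Ae^{-\theta t/2}\qquad\text{on $V_+$, for all $t\geq0$.}
\end{equation}

\subsection{{\bf Proof of Proposition \ref{prop:small}}}

We will use the following two lemmas, whose proofs are given afterwards.

\begin{lem}\label{lem:order}
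There is a constant $S_1$ such that $R_{-S_1}\leq f\leq R_{S_1}$ for all $f\in G(V_+)\cup G(V_-)$.
\end{lem}

\begin{lem}\label{lem:conj}
There is an element $\Phi\in G(Y)$ such that every $f\in G(V_+)\cup G(V_-)$ is a product of at most $14$ conjugates of $\Phi$ and $\Phi^{-1}$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:small}]
Choose $\delta$ so that $d(x,y)\leq\delta$ implies $|v(x)-v(y)|<\theta/4$. Let $f_t$ be an isotopy which moves every point by at most $\delta$. Take a function $\chi$ which is compactly supported in $V_+$ and equals $1$ on $\{v\geq-\theta/2\}$. Let $f^+_t$ be the isotopy generated by $\chi H^f_t$, so that $f^+\in G(V_+)$.

If $v(x)>0$, the trajectory $f_t(x)$ stays in $\{v>-\theta/4\}$, where the two Hamiltonians agree. Hence $f^+_t(x)=f_t(x)$. It follows that $f^-_t=(f^+_t)^{-1}f_t$ is supported in the compact set $\{v\leq0\}\subset V_-$. We have shown that
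$$\cB\subset G(V_+)\cdot G(V_-).$$
Lemma \ref{lem:order} now gives (1), with $S=2S_1$, and Lemma \ref{lem:conj} gives the first assertion of (2). An element supported in a Darboux ball is conjugate to an element of $G(V_+)$ or of $G(V_-)$, so the second assertion follows as well.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:order}]
Put $m(t)=2Ae^{-\theta t/2}$, and choose a smooth function $\sigma:\RR\to[-2,2]$ which is the identity on $[-1,1]$. Let $c_t$, $t\geq0$, be the flow of the Hamiltonian
$$u_t=m(t)\,\sigma\big(u/m(t)\big).$$
By (\ref{eq:decay}), $u_t=u$ on the open set $\phi^t(V_+)$. Hence $c_t=\phi^t$ on $V_+$. On the other hand $|u_t|\leq2m(t)$, and $S_0=\int_0^\infty2m$ is finite. By Lemma \ref{lem:basic}, for every $T$ the class $c$ of the path $(c_t)_{0\leq t\leq T}$ satisfies
$$R_{-S_0}\leq c^{\pm1}\leq R_{S_0}.$$

Let $f_t$ be an isotopy compactly supported in $V_+$. The class $cfc^{-1}$ is represented by $c_Tf_tc_T^{-1}$, whose Hamiltonian is $(e^{\kappa_T}H^f_t)\circ c_T^{-1}$. By (\ref{eq:decay}), this has absolute value at most $1$ if $T$ is large. Then $R_{-1}\leq cfc^{-1}\leq R_1$. Writing $f=c^{-1}(cfc^{-1})c$, we obtain the required bound with $S_1=2S_0+1$. Note that $T$ depends on $f$, but $S_1$ does not.
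\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:conj}]
We use two known results.
\begin{itemize}
\item The universal cover of the identity component of the group of compactly supported contactomorphisms of a contact manifold is perfect (Rybicki \cite{Ry}). In particular $G(V)$ is perfect for every open set $V\subset Y$.
\item Let $H$ be a subgroup of a group, and let $\Phi$ be an element such that the subgroups $\Phi^jH\Phi^{-j}$, $j\geq0$, pairwise commute. Then every element of $[H,H]$ is a product of at most $14$ conjugates of $\Phi^{\pm1}$ (Burago, Ivanov and Polterovich \cite[Theorem 2.2]{BIP}).
\end{itemize}

Choose $s>0$ such that $|v\circ R_r-v|\leq\theta$ for $0\leq r\leq s$. By (\ref{eq:decay}), we may choose $T$ so that $v\geq2\theta$ and $|u|\leq s\theta/4$ on $\phi^T(V_+)$. Put $V=R_s\phi^T(V_+)$. The Reeb segments from $\phi^T(V_+)$ to $V$ stay in $\{v\geq\theta\}$, so (b) gives
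$$v\geq\theta\quad\text{and}\quad u\leq-s\theta/4\qquad\text{on $V$.}$$
On $\{v\geq\theta\}$ we have $|u\circ\phi^t|\leq e^{-\theta t/2}\max|u|$ for $t\geq0$. Hence, for $\tau$ large, $\phi^t(V)\cap V=\emptyset$ for all $t\geq\tau$. The sets $\phi^{j\tau}(V)$, $j\geq0$, are then pairwise disjoint.

Let $\Phi$ be the class of $(\phi^t)_{0\leq t\leq\tau}$. Isotopies with disjoint supports commute, so the two results above apply to $H=G(V)$. Since $G(V_+)$ is conjugate to $G(V)$, the claim follows for $V_+$. For $V_-$ the same argument uses the flow of $-X$, and so the element $\Phi^{-1}$, once $\tau$ is large enough for both sets.
\end{proof}

\section{{\bf The fragmentation metric and quasimorphisms}}\label{sec:coarse}

For each $f\in G(Y)$ choose a copy $h_*f$, and for each $f'\in G(Y')$ choose a copy $h^*f'$. By Proposition \ref{prop:small}(2), there is a common upper bound $b$ for $\nu$ on $\cB$ and for $\nu'$ on $\cB'$. Proposition \ref{prop:copy}(2) and (B) show that whenever $f'_k$ approximates $f$,
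\begin{equation}\label{eq:late}
\rho'(f'_k,h_*f)\leq3b\quad\text{and}\quad R'_{-3S'}\cdot h_*f\leq f'_k\leq R'_{3S'}\cdot h_*f
\end{equation}
for all large $k$.

\subsection{{\bf Proof of Theorem \ref{thm:coarse}}}

Let $f'_k$ and $g'_k$ approximate $f$ and $g$. Throughout, $k$ is taken large.

{\bf Part (1).} By (A), $f'_kg'_k$ approximates $fg$. Applying (\ref{eq:late}) three times and using the bi-invariance of $\rho'$, we get $\rho'(h_*(fg),h_*f\cdot h_*g)\leq9b$.

{\bf The upper bound in part (3).} Choose a non-empty open set $U$ as in Definition \ref{def:homeo}, so small that $h(\overline U)$ lies in the interior of a Darboux ball of $Y'$. By Lemma \ref{lem:local}, each $e\in G(U)$ is approximated by elements supported in that ball.

Let $N=\rho(f,g)$. Since every Darboux ball can be moved into $U$, we can write
$$f=a_1e_1a_1^{-1}\cdots a_Ne_Na_N^{-1}\,g,\qquad e_i\in G(U),\quad a_i\in G(Y).$$
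Approximate the $e_i$ as just described, and approximate the $a_i$ arbitrarily. By (A), this produces a sequence approximating $f$ whose $k$-th term is at distance at most $N$ from $g'_k$. By (\ref{eq:late}),
\begin{equation}\label{eq:upper}
\rho'(h_*f,h_*g)\leq\rho(f,g)+6b.
\end{equation}
The same inequality holds for $h^*$.

{\bf Part (2), and the lower bound in part (3).} By (B), $f$ is a copy of $f'_k$, so $\rho(h^*f'_k,f)\leq3b$. By (\ref{eq:late}) and the inequality (\ref{eq:upper}) for $h^*$, we have $\rho(h^*h_*f,h^*f'_k)\leq9b$. Thus $\rho(h^*h_*f,f)\leq12b$. It follows that
$$\rho(f,g)\leq\rho(h^*h_*f,h^*h_*g)+24b\leq\rho'(h_*f,h_*g)+30b.$$

{\bf Part (4).} Write $g=pf$ with $p\geq1$, and approximate $p$ by elements $p'_k\geq1$. Then $p'_kf'_k$ approximates $g$, and (\ref{eq:late}) gives
$$h_*f\leq R'_{3S'}\,f'_k\leq R'_{3S'}\,p'_kf'_k\leq R'_{6S'}\cdot h_*g.$$

The statements with $Y$ and $Y'$ exchanged follow by applying the above to $h^{-1}$. \qed

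\subsection{{\bf Proof of Theorem \ref{thm:qm}}}

Let $q'\in Q(Y')$. By Proposition \ref{prop:small}(2), $q'$ is bounded on the elements supported in Darboux balls. Hence there is a constant $L$ such that
\begin{equation}\label{eq:lip}
|q'(f')-q'(g')|\leq L\,\rho'(f',g')\qquad\text{for all }f',g'\in G(Y').
\end{equation}
Together with Theorem \ref{thm:coarse}(1), this shows that $q'\circ h_*$ is a quasimorphism on $G(Y)$. Let
$$q(f)=\lim_{m\to\infty}\frac{q'(h_*(f^m))}{m}$$
be its homogenization. The map $q'\mapsto q$ is linear. By (\ref{eq:lip}) and Proposition \ref{prop:copy}(2), it does not depend on the copies chosen.

The same construction for $h^{-1}$ sends $q$ to a homogeneous quasimorphism at bounded distance from $q'\circ h_*\circ h^*$. By Theorem \ref{thm:coarse}(2) and (\ref{eq:lip}), the latter is at bounded distance from $q'$. Two homogeneous quasimorphisms at bounded distance are equal, so we recover $q'$. By symmetry, the two constructions are mutually inverse.

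Finally, suppose that $q'$ is monotone and that $f\leq g$. Then $f^m\leq g^m$ for all $m\geq1$. Theorem \ref{thm:coarse}(4) gives
$$q'(h_*(f^m))\leq q'(R'_C\cdot h_*(g^m))\leq q'(h_*(g^m))+C',$$
with $C'$ independent of $m$. Dividing by $m$ and passing to the limit yields $q(f)\leq q(g)$. The converse follows by applying this to $h^{-1}$. \qed

\end{document}
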